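# The congruence subgroup theorem and Cauchy's theorem without semisimplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Chang, Kolt, Wang and Zhang that the projective $SL_2(\mathbb Z)$-representation on the Higman ideal of a modular category has a congruence kernel. More generally, we determine the structure of the representation generated by all characters: it is a direct sum of symmetric powers of $\mathbb C^2$ tensored with projectively congruence representations. We also prove Cauchy's theorem for all modular categories and all finite-dimensional complex Hopf algebras.

## 1. Introduction

A *modular category* $\mathcal C$ is a finite ribbon category over $\mathbb C$ with non-degenerate braiding. It need not be semisimple. The finite-dimensional commutative algebra $Z=\mathrm{End}(\mathrm{id}_{\mathcal C})$ carries Lyubashenko's projective action of $SL_2(\mathbb Z)$. This action is generated by a Fourier transform $S$ and by multiplication $T$ by the twist $\theta$.

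Each object $Y$ has a character $\phi_Y\in Z$, defined in §2. It also has a Hopf link operator $\Omega_Y\in Z$, given by a meridian coloured $Y$. Put
$$G=\mathrm{span}\{\phi_Y\},\qquad A=\mathrm{span}\{\Omega_Y\},\qquad \mathrm{Hig}=\mathrm{span}\{\phi_P: P\text{ projective}\}.$$
The space $G$ is a copy of the complexified Grothendieck group, $A$ is a subalgebra, and $\mathrm{Hig}$ is the *Higman ideal*. All three equal $Z$ when $\mathcal C$ is semisimple.

Write $\theta=\theta_se^{n}$ with $\theta_s\in Z$ semisimple and $n\in Z$ nilpotent. By Etingof's form of Vafa's theorem [E], $\theta_s$ has finite order $N$.

### Previous results

For semisimple $\mathcal C$, Ng and Schauenburg [NS2] proved that the projective kernel is a congruence subgroup of level $N$. This followed work of Bantay [B] and Sommerhäuser–Zhu [SZ]. Linear lifts were treated in [DLN].

Without semisimplicity, $T$ can have infinite order. Cohen–Westreich [CW] and Gainutdinov–Runkel [GR] proved that $\mathrm{Hig}$ is a subrepresentation. Chang, Kolt, Wang and Zhang [CKWZ] conjectured that its projective kernel is a congruence subgroup of level $\mathrm{ord}(T|_{\mathrm{Hig}})$. They verified this for small quantum $\mathfrak{sl}_2$ and for doubles of Nichols Hopf algebras.

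Decompositions into algebraic and finite factors have been computed in particular families, notably versions of quantum $\mathfrak{sl}_2$ ([K, §3.5], [FGST], [F]). I know of no general result of this kind.

Cauchy's theorem is known for semisimple Hopf algebras [KSZ], semisimple quasi-Hopf algebras [NS1] and spherical fusion categories [BNRW].

### New results

**Theorem A.** For every modular category, the kernel of the projective action of $SL_2(\mathbb Z)$ on $\mathrm{Hig}$ is a congruence subgroup of level $N=\mathrm{ord}(T|_{\mathrm{Hig}})$.

This is the conjecture of [CKWZ]. We deduce it from a stronger theorem. Let $\mathfrak s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $\mathfrak t=\begin{pmatrix}1&1\\0&1\end{pmatrix}$, and let $\rho$ be any linear lift of the action on $Z$.

**Theorem B.** Let $U\subseteq Z$ be the subrepresentation generated by all characters $\phi_Y$.

1. $U$ is the subalgebra $A[\theta]$.
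2. There are an algebraic representation $\alpha$ of $SL_2(\mathbb C)$ on $U$ and a commuting representation $\eta$ of $SL_2(\mathbb Z)$ on $U$ such that
$$\rho(g)|_U=\alpha(g)\eta(g),\qquad \alpha(\mathfrak t)=e^n,\qquad \eta(\mathfrak t)\in\mathbb C^\times\theta_s .$$
The projective kernel of $\eta$ is a congruence subgroup of level $N$.
3. There is an $\eta$-stable decomposition $G=\bigoplus_{k\ge0}W_k$ with
$$U\cong\bigoplus_{k\ge 0}\mathrm{Sym}^k(\mathbb C^2)\otimes W_k .$$

In particular, the whole complexified Grothendieck group carries a projective representation of $SL_2(\mathbb Z/N)$, in which $\mathfrak t$ acts on simple objects by their twists. As in [NS2], the congruence statements are projective. We make no claim about $Z/U$.

**Theorem C (Cauchy's theorem).**

1. Every maximal ideal of the ring of algebraic integers that contains $\mathrm{FPdim}(\mathcal C)$ contains $N$.
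2. For any finite-dimensional complex Hopf algebra $H$, every prime dividing $\dim H$ divides the Etingof–Gelaki quasi-exponent $\mathrm{qexp}(H)$.

### Method

We use the central construction of Kerler's paper [K, §§3.1–3.2]. One splits a link component, lifts it to the coend, and evaluates it on the integral *modified by a central element*. We colour the two components of a Hopf link in this way and place a projective object on a torus knot between them. This gives an $SL_2(\mathbb Z)$-equivariant family of bilinear forms on all of $Z$.

As in [SZ, NS2], torus knots give rotation operators, to which we apply Galois conjugation. Here the resulting forms are quasi-polynomial in the slope, rather than periodic. The polynomial part produces $\alpha$ and the periodic part produces $\eta$.

## 2. Conventions and quoted results

Let $X_0=\mathbf 1,X_1,\dots$ be the simple objects and $P_i$ their projective covers. We take $\mathcal C$ strictly pivotal.

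**Modified trace** [DGGPR, §2]. Projective objects carry a cyclic trace $t$ that is compatible with left and right partial traces. For $P$ projective and $Y$ arbitrary, it gives a non-degenerate pairing between $\mathrm{Hom}(P,Y)$ and $\mathrm{Hom}(Y,P)$. We write $x_\mu:P\to Y$ and $x^\mu:Y\to P$ for dual bases.

An element of $Z$ is determined by its values on projectives. The character of $Y$ is defined by
$$(\phi_Y)_P=\sum_\mu x^\mu x_\mu,\qquad\text{equivalently}\qquad t_P(\phi_Yf)=\mathrm{Tr}\big(f^*\mid \mathrm{Hom}(P,Y)\big).$$
Put $\phi_i=\phi_{X_i}$, $\tau_i(z)=t_{P_i}(z_{P_i})$ and $K=\bigcap_i\ker\tau_i$. The $\phi_i$ span $G$ and $\tau_i(\phi_j)=\delta_{ij}$, so $Z=G\oplus K$.

An element $z\in Z$ multiplies $\phi_i$ by the scalar $z_{X_i}$. In particular $nG=0$. We also have:

$$\text{if } t_P(z_Pf)=0\text{ for all projective }P\text{ and nilpotent }f,\text{ then }z\in G.\tag{1}$$

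Indeed, $z-\sum_i\tau_i(z)\phi_i$ then pairs to zero with each local algebra $\mathrm{End}(P_j)$.

**Coend and integral** [K, §2], [DGGPR, §2]. The coend $L=\int^YY^*\otimes Y$ has a nonzero two-sided integral $\Lambda:\mathbf 1\to L$.

Let $F_Q$ be the functor $Y\mapsto Y\otimes Q$. Its natural endomorphisms $\beta$ correspond bijectively to morphisms $\hat\beta:L\otimes Q\to Q$, through the dinatural family $(\mathrm{ev}_Y\otimes1)(1\otimes\beta_Y)$. Set
$$\mathrm{ptr}^\Lambda(\beta)=\hat\beta\circ(\Lambda\otimes 1_Q)\in\mathrm{End}(Q).$$
Pairing the defining equation of the integral with $\hat z:L\to\mathbf 1$ gives
$$\mathrm{ptr}^\Lambda\big(Y\mapsto z_{Y\otimes Q}\big)=\hat z(\Lambda)\,1_Q\qquad(z\in Z).\tag{2}$$

**Links with central colours** [K, §3.1, Lemma 8]. Consider a framed oriented link in $S^3$ with one component coloured by a projective object. Colour each other component by an object or by an element $z\in Z$.

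To evaluate the link, cut the projective component open. Split each $z$-coloured component along a band, insert $z$ on it, lift to $L$ and evaluate on $\Lambda$. Finally apply $t$. The result is a link invariant.

Kerler assumes that the colours are invariant under the antipode. He uses this only to change the side on which a band is attached, and for oriented components that side is prescribed. Crossings and full twists of bands have no effect, because we evaluate on morphisms $\mathbf 1\to L$.

**The modular action** [L], [GR]. The element $S(z)$ is the operator of a $0$-framed positive meridian coloured $z$. The map $S$ is invertible, and
$$\rho(\mathfrak t)\in\mathbb C^\times T,\qquad \rho(\mathfrak s)\in\mathbb C^\times S^{\pm1}.$$
The sign depends on orientation conventions and will not matter. The square $S^2$ is a multiple of the duality involution, so it commutes with $T$ and preserves $G$. The subspace $\mathrm{Hig}$ is invariant [GR, Theorem 1.4].

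**TQFT** [DGGPR, Theorem 1.1 and §1.2]. Suppose all central colours are $1$. Up to a nonzero scalar, the link evaluation is then an invariant of the manifold obtained by surgery on those components, containing the remaining coloured link.

This invariant extends to a symmetric monoidal functor on *admissible* decorated cobordisms. These are the cobordisms in which every component disjoint from the incoming boundary contains a projective edge. We use this result only in Lemma 6.

## 3. Integrating an idempotent

Let $Q\ne0$ be projective. For $\beta\in\mathrm{End}(F_Q)$ put $\langle\beta\rangle=t_Q(\mathrm{ptr}^\Lambda\beta)$. Each $z\in Z$ gives two central elements of $\mathrm{End}(F_Q)$:
$$z^{\rm in}_Y=z_Y\otimes1_Q,\qquad z^{\rm out}_Y=z_{Y\otimes Q}.$$

**Lemma 1.** For a suitable normalization of $\Lambda$, the following hold.

(a) The functor $F_Q$, and each of its direct summands, is a finite direct sum of functors $F_{ij}=\mathrm{Hom}(P_i,-)\otimes_{\mathbb C}P_j$.

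(b) If $\varepsilon\in\mathrm{End}(F_Q)$ is an idempotent with image $\bigoplus F_{ij}^{\oplus m_{ij}}$, then
$$\langle\varepsilon\, z^{\rm in}w^{\rm out}\rangle=\sum_{i,j} m_{ij}\,\tau_i(z)\tau_j(w).$$

(c) $S\phi_Y=\Omega_Y$. In particular $SG=S^{-1}G=A$.

Part (c) is known [GR]. The computation below is related to the chromatic maps of [CGPT].

*Proof.* (a) Identify $\mathcal C$ with right modules over a finite-dimensional algebra $R$. Since $F_Q$ is exact, it equals $-\otimes_RV$ for a bimodule $V$ that is projective on the left. Hence
$$\mathrm{Ext}^1_{R\text{-}R}\big(V,\mathrm{Hom}_{\mathbb C}(X_i,X_j)\big)=\mathrm{Ext}^1_{\mathcal C}(X_i\otimes Q,X_j)=0,$$
because $X_i\otimes Q$ is projective. Every simple bimodule has the form $\mathrm{Hom}_{\mathbb C}(X_i,X_j)$, so $V$ is a projective bimodule. The indecomposable projective bimodules give the functors $F_{ij}$.

(b) For $P$ projective and $h\in\mathrm{End}(P\otimes Q)$, define $\beta^h\in\mathrm{End}(F_Q)$ by
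$$\beta^h_Y=\sum_\mu(x_\mu\otimes1)\,h\,(x^\mu\otimes1).$$
Consider natural maps $\iota:F_{ij}\to F_Q$ and $\pi:F_Q\to F_{ij}$. By Yoneda's lemma and non-degeneracy of $t$, they have the form
$$\iota_Y(x\otimes-)=(x\otimes1)b,\qquad \pi_Y=\sum_\mu x_\mu\otimes b'(x^\mu\otimes1),$$
with $b:P_j\to P_i\otimes Q$ and $b':P_i\otimes Q\to P_j$. Thus $\iota\pi=\beta^{bb'}$. By (a), the $\beta^h$ span $\mathrm{End}(F_Q)$.

We claim that
$$\mathrm{ptr}^\Lambda(\beta^h)=\kappa\,\mathrm{ptr}_P(h),\qquad \kappa=\hat\phi_0(\Lambda),\tag{3}$$
where $\mathrm{ptr}_P$ is the ordinary left partial trace. Let $k:L\to P^*\otimes P$ be induced by the dinatural family $\sum_\mu x_\mu^*\otimes x^\mu$. By definition,
$$\mathrm{ptr}^\Lambda(\beta^h)=(\mathrm{ev}_P\otimes1)(1\otimes h)(k\Lambda\otimes1).$$
It therefore suffices to show that $k\Lambda=\kappa\,\widetilde{\mathrm{coev}}_P$.

Take $Q=P^*$ and $h=\mathrm{coev}_P\,\widetilde{\mathrm{ev}}_P$. The partial trace property shows that $\widetilde{\mathrm{ev}}_P(x^\mu\otimes1)$ and $(x_\mu\otimes1)\mathrm{coev}_P$ are dual bases of $\mathrm{Hom}(Y\otimes P^*,\mathbf 1)$ and $\mathrm{Hom}(\mathbf 1,Y\otimes P^*)$. So $\beta^h_Y=(\phi_0)_{Y\otimes P^*}$. Equation (2) now reads
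$$(1\otimes\widetilde{\mathrm{ev}}_P)(k\Lambda\otimes1)=\kappa\,1_{P^*}.$$
This proves the claim.

The map $\Lambda\otimes1_Q$ is nonzero, so non-degeneracy of $t$ shows that $\mathrm{ptr}^\Lambda\neq0$. Hence $\kappa\ne0$. Normalize $\Lambda$ so that $\kappa=1$. Then $\langle\beta^h\rangle=t_{P\otimes Q}(h)$.

Now suppose $\pi\iota=1$. Then $b'(f\otimes1)b=t_{P_i}(f)1_{P_j}$ for all $f\in\mathrm{End}(P_i)$. Therefore
$$\langle\iota\pi\,z^{\rm in}w^{\rm out}\rangle=t_{P_j}\big(w_{P_j}\,b'(z_{P_i}\otimes1)b\big)=\tau_i(z)\tau_j(w).$$
Summing over the summands of the image of $\varepsilon$ proves (b).

(c) By cyclicity,
$$\langle\beta^h\phi_Y^{\rm in}\rangle=t_{P\otimes Q}\Big(h\sum_\mu x^\mu x_\mu\otimes1\Big)=t_{Y\otimes Q}(\beta^h_Y).$$
So $\langle\beta\phi_Y^{\rm in}\rangle=t_{Y\otimes Q}(\beta_Y)$ for all $\beta$. Take $\beta$ to be the double braiding composed with $1\otimes f$. This gives $t_Q(f\,S\phi_Y)=t_Q(f\,\Omega_Y)$ for all $f\in\mathrm{End}(Q)$. ∎

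## 4. Torus knots are quasi-polynomial in the slope

In $S^3\subset\mathbb C^2$, let $K_1=S^1\times\{0\}$ and $K_2=\{0\}\times S^1$ form the $0$-framed positive Hopf link. For a primitive integer vector $v=(a,c)$, regarded as a column, let $\gamma_v$ be the knot
$$x\mapsto(e^{icx},e^{iax})/\sqrt2,$$
framed by the torus on which it lies.

Fix an indecomposable projective $P$. Let $J_v(z,w)$ be the evaluation of the link with $K_1$, $K_2$, $\gamma_v$ coloured $z$, $w$, $P$ respectively. Put
$$B^P_v(z,w)=J_v(z,S^{-1}w).$$
We often omit $P$.

In $B_v(z,w)$, the component $K_2$ simply inserts $w$ on the bundle of strands passing through its spanning disc. Since $\gamma_{(1,0)}$ is a meridian of $K_1$,
$$B^{P_i}_{(1,0)}(z,w)=\tau_i\big(S(zw)\big).\tag{4}$$

Write $\bar g$ for the conjugate of $g$ by $\mathrm{diag}(-1,1)$.

**Lemma 2.** For all $g\in SL_2(\mathbb Z)$,
$$B_{gv}(z,w)=B_v\big(\rho(g)^{-1}z,\ \rho(\bar g)^{-1}w\big).$$

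*Proof.* Inserting $\theta$ on the bundle of strands through $K_2$ performs a full twist. This takes $\gamma_{(a,c)}$ to $\gamma_{(a+c,c)}$ with its torus framing, and it adds $1$ to the framing of $K_1$. Thus
$$B_{\mathfrak tv}(z,w)=B_v(T^{-1}z,Tw).$$
Exchanging the coordinates of $\mathbb C^2$ preserves orientations and gives $J_{(a,c)}(z,w)=J_{(c,a)}(w,z)$.

Put $\mathfrak u=\mathfrak s^{-1}\mathfrak t^{-1}\mathfrak s=\begin{pmatrix}1&0\\1&1\end{pmatrix}$ and $\tilde T=S^{-1}TS=STS^{-1}$. The two identities combine to give
$$B_{\mathfrak uv}(z,w)=B_v(\tilde Tz,\tilde T^{-1}w).\tag{5}$$
This proves the lemma for the generators $\mathfrak t$ and $\mathfrak u$. The scalars in $\rho$ cancel because $\bar{\mathfrak t}=\mathfrak t^{-1}$ and $\bar{\mathfrak u}=\mathfrak u^{-1}$. ∎

**Lemma 3.** Fix $c\ge1$. There are integers $m_{ij}(\zeta)\ge0$, indexed by the $cN$-th roots of unity, with the following property. For every $a$ coprime to $c$, with $r=a/c$,
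$$B_{(a,c)}(z,w)=\sum_{i,j}\nu_{ij}(a,c)\,\tau_i(e^{-rn}z)\,\tau_j(e^{rn}w),\qquad \nu_{ij}(a,c)=\sum_\zeta m_{ij}(\zeta)\zeta^a.\tag{6}$$
In particular, $\nu_{ij}(a,c)=B_{(a,c)}(\phi_i,\phi_j)$.

*Proof.* Take a disc with a framed centre and $c$ equally spaced, radially framed points around it. Rotate these points through $2\pi/c$, keeping the central frame fixed. This framed braid defines a natural automorphism $\beta$ of $F_Q$, where $Q=P^{\otimes c}$.

The link $K_1\cup\gamma_{(a,c)}$ is the closure of the $a$-th power of this braid, with axis $K_2$. Hence
$$B_{(a,c)}(z,w)=\langle\beta^az^{\rm in}w^{\rm out}\rangle .$$
The $c$-th power of the braid is a full twist with the central strand untwisted. So $\beta^c=\theta^{\rm out}(\theta^{\rm in})^{-1}$.

Put $\beta_0=\beta\exp\big((n^{\rm in}-n^{\rm out})/c\big)$. Then
$$\beta_0^c=\theta_s^{\rm out}(\theta_s^{\rm in})^{-1},\tag{7}$$
so $\beta_0^{cN}=1$. Write $\beta_0=\sum_\zeta\zeta\varepsilon_\zeta$ with orthogonal idempotents $\varepsilon_\zeta$. Let $m_{ij}(\zeta)$ be the multiplicity of $F_{ij}$ in the image of $\varepsilon_\zeta$. Since
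$$\beta^a=\sum_\zeta\zeta^a\varepsilon_\zeta\,(e^{-rn})^{\rm in}(e^{rn})^{\rm out},$$
Lemma 1(b) gives (6). The last assertion follows from $nG=0$. ∎

**Proposition 4.** There is a multiple $M$ of $N$ with the following property. For each $P$, on each residue class of primitive vectors modulo $M$, the map $v\mapsto B^P_v$ is the restriction of a polynomial map on $\mathbb C^2$.

*Proof.* Fix a basis of $Z$ containing the $\phi_i$. By Lemma 2, all the numbers $\nu_{ij}(a,c)$ lie in the field generated by the entries of $\rho(\mathfrak s)$, $\rho(\mathfrak t)$ and the finitely many forms $B^P_{(1,0)}$. The algebraic numbers in a finitely generated field form a number field. The $\nu_{ij}(a,c)$ are cyclotomic, so they all lie in one field $\mathbb Q(\zeta_M)$. We may assume $N\mid M$.

*Step 1: $\nu_{ij}(a,c)$ depends on $a$ only modulo $M$.* Let $a\equiv a'\pmod M$, with both coprime to $c$. Write $cM=M'M''$, where every prime factor of $M'$ divides $c$ and $M''$ is coprime to $c$. Choose $q$ with
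$$q\equiv a'/a \pmod{M'},\qquad q\equiv1\pmod{M''}.$$
Then $q\equiv1\pmod M$ and $qa\equiv a'\pmod{cM}$. The automorphism $\zeta_{cM}\mapsto\zeta_{cM}^q$ fixes $\mathbb Q(\zeta_M)$ and sends $\nu_{ij}(a,c)$ to $\nu_{ij}(a',c)$. So these numbers are equal.

*Step 2: polynomiality in each variable.* Let $d=2\dim Z$. By (6) and Step 1, for fixed $c\geq1$ the form $B_{(a,c)}$ is polynomial in $a$ of degree at most $d$ on each class modulo $M$. Lemma 2 with $g=-1$ gives the same for $c\le-1$. Lemma 2 with $g=\mathfrak s$ gives the corresponding statement in $c$ for fixed $a\ne0$.

*Step 3: interpolation.* Fix a class $(a_0,c_0)$ modulo $M$ that contains primitive vectors. For nonzero $c\equiv c_0$, let $f_c(a)$ be the polynomial from Step 2. Choose distinct nonzero $c_1,\dots,c_{d+1}\equiv c_0$, with Lagrange polynomials $\ell_k$, and put
$$\Pi(a,c)=\sum_kf_{c_k}(a)\,\ell_k(c).$$
Fix a nonzero $c\equiv c_0$. Since $\gcd(a_0,c_0,M)=1$, infinitely many nonzero $a\equiv a_0$ are coprime to $cc_1\cdots c_{d+1}$. For these $a$, polynomiality in the second variable gives $f_c(a)=\Pi(a,c)$. Hence $f_c=\Pi(\cdot,c)$.

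Thus $B_v=\Pi(v)$ whenever $c\ne0$. The remaining vectors $(\pm1,0)$ are covered by polynomiality in $c$. ∎

## 5. The orbit of the space of characters

The group $\{\pm\mathfrak t^k\}$ preserves $G$. So for $r=g\cdot\infty\in\mathbb P^1(\mathbb Q)$ we may define $G_r=\rho(g)G$. Then
$$G_\infty=G,\qquad G_0=A,\qquad \rho(g)G_r=G_{g\cdot r},\qquad U=\sum_rG_r .$$
Put $I=S^{-1}K$.

**Lemma 5.** The subspace $I$ is a nilpotent ideal, and $Z=G_r\oplus I$ for every $r\in\mathbb Q$. Moreover, $\theta_s\in A$.

*Proof.* Let $I'=\{z:zZ\subseteq I\}$ be the largest ideal contained in $I$. By (4), it is the common left radical of the forms $B^P_{(1,0)}$.

Let $g$ have first column $(a,c)$ with $c\ge1$. By Lemma 2, the common left radical of the forms $B^P_{(a,c)}$ is $\rho(g)I'$. By (6), it contains $e^{(a/c)n}K$. Since $\dim I=\dim K$, we conclude that
$$I'=I,\qquad \rho(g)I=e^{(a/c)n}K .$$
Because $nG=0$ and $Z=G\oplus K$, it follows that $Z=G\oplus\rho(g)I$. Applying $\rho(g)^{-1}$ gives $Z=G_r\oplus I$ for $r=g^{-1}\cdot\infty$. Every rational $r$ arises in this way. In particular, $Z=A\oplus I$.

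Suppose $I$ is not nilpotent. Then it contains a nonzero idempotent $e$. Choose $P_i$ on which $e$ acts as the identity. Then $0\ne\phi_{P_i}=e\phi_{P_i}\in I$. But $\phi_{P_i}\in\mathrm{Hig}=S(\mathrm{Hig})\subseteq A$, which contradicts $A\cap I=0$.

Finally, each idempotent of $Z$ is congruent modulo $I$ to an idempotent of $A$. Since $I$ is nilpotent and $Z$ is commutative, the two are equal. Hence $\theta_s\in A$. ∎

**Lemma 6.** Let $r=a/c$ be in lowest terms, with $c\geq1$. Then every product of $c$ elements of $G_r$ lies in $\theta^aA$.

*Proof.* The case $c=1$ is clear. Otherwise write
$$r=k_1-\cfrac1{k_2-\cfrac1{\ddots-1/k_m}},\qquad k_2,\dots,k_m\ge2 .$$
The space $G_r$ is spanned by the elements $z_Y=T^{k_1}ST^{k_2}S\cdots T^{k_m}\Omega_Y$. Put $w=\theta^{-a}z_{Y_1}\cdots z_{Y_c}$. By (1) and Lemma 1(c), it suffices to prove that $t_P\big((Sw)_Pf\big)=0$ for $P$ projective and $f$ nilpotent.

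This number is the evaluation of the following link:

- a central unknot with colour $1\in Z$ and framing $ck_1-a$;
- a meridian of it, coloured $P$ and carrying the coupon $f$;
- $c$ chains of unknots attached to it, each with colour $1\in Z$ and framings $k_2,\dots,k_m$;
- a meridian coloured $Y_j$ at the end of the $j$-th chain.

Surgery on the components coloured $1$ gives the boundary of a star-shaped plumbing. This manifold is Seifert fibred over $S^2$. The $P$-component is a regular fibre, and the $Y_j$-components are the singular fibres. Up to sign, the Euler number is
$$(ck_1-a)-c(k_1-r)=0 .$$
The manifold is therefore the mapping torus of a periodic map of a connected closed oriented surface $\Sigma$, and the Seifert fibres are the orbits of the suspension flow [Sc, §5].

Mark $\Sigma$ by its intersections with the coloured link. The $P$-component meets $\Sigma$ in $\ell\ge1$ points, which the monodromy permutes cyclically.

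Since $\Sigma$ has a projective marking, both bent cylinders over it are admissible. Thus the marked surface is dualizable. Up to a nonzero scalar, the invariant of the mapping torus is then a trace on the state space of $\Sigma$, namely $\mathrm{Tr}(\Phi f_1)$. Here $\Phi$ is the operator of the decorated mapping cylinder, and $f_j$ inserts $f$ at the $j$-th $P$-point.

The $f_j$ are commuting nilpotent operators, and $\Phi f_j=f_{j+1}\Phi$ with indices modulo $\ell$. So $\mathrm{Tr}(\Phi f_j)$ is independent of $j$. Also, $\sum_jf_j$ is nilpotent and commutes with $\Phi$. Hence
$$\ell\,\mathrm{Tr}(\Phi f_1)=\mathrm{Tr}\Big(\Phi\sum_jf_j\Big)=0 .\qquad∎$$

**Proposition 7.** We have $G_r=e^{rn}A$ for every $r\in\mathbb Q$, and $U=\sum_{r\in\mathbb Q}G_r=A[\theta]$.

*Proof.* Let $r=a/c$ as above. By Lemma 5, $G_r$ meets $1+I$. So it contains a unit, and is therefore spanned by units.

For a unit $z\in G_r$, write $ze^{-rn}=y(1+x)$ with $y\in A^\times$ and $x\in I$. Lemmas 5 and 6 give
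$$(ze^{-rn})^c=z^c\theta^{-a}\theta_s^a\in A.$$
Hence $(1+x)^c\in A\cap(1+I)=\{1\}$. Since $x$ is nilpotent, $x=0$. Thus $G_r\subseteq e^{rn}A$, and the dimensions agree.

It follows that $\sum_{r\in\mathbb Q^\times}G_r=A[n]=A[\theta]$. This space is stable under $\rho(\mathfrak s)$ and contains $G_0$, so it also contains $G_\infty$. ∎

## 6. Proof of Theorems A and B

Proposition 7 proves B(1). Take $M$ as in Proposition 4, and let $\Gamma(M)$ be the principal congruence subgroup. Let $\mathbb G$ be the Zariski closure of
$$\{(g,\rho(g),\rho(\bar g)):g\in\Gamma(M)\}\subset SL_2(\mathbb C)\times GL(Z)\times GL(Z).$$
Since $\Gamma(M)$ is Zariski dense in $SL_2(\mathbb C)$, the projection $\mathbb G\to SL_2(\mathbb C)$ is onto.

**Step 1: if $(1,u,u')\in\mathbb G$, then $u|_U$ is multiplication by an element of $A$.**

Let $\Pi$ be the polynomial of Proposition 4 for the class of $v=(1,0)$. Lemma 2 gives
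$$\Pi(gv)\big(\rho(g)z,\rho(\bar g)w\big)=B^P_v(z,w)\qquad(g\in\Gamma(M)).$$
This polynomial identity extends to $\mathbb G$. At $(1,u,u')$, by (4), it says that
$$u(z)\,u'(w)\equiv zw\pmod I .$$
Taking $w=1$, and then also $z=1$, gives $u(z)\equiv yz\pmod I$ with $y=u(1)$.

Fix $r\in\mathbb Q$. Consider the open set of points $(g,h,h')\in\mathbb G$ with $g\cdot r\neq\infty$. On this set, the condition
$$h(e^{rn}A)\subseteq e^{(g\cdot r)n}A$$
is closed. By Proposition 7 it holds on a dense subset, so it holds at $(1,u,u')$. Thus $u$ preserves every $G_r$ with $r\in\mathbb Q$. In particular $y\in A$.

For $z\in G_r$ we now have $u(z)-yz\in G_r\cap I=0$. These spaces span $U$, which proves Step 1.

**Step 2: $u|_U$ is a scalar.**

The triple $(\mathfrak s,\rho(\mathfrak s),\rho(\bar{\mathfrak s}))$ normalizes $\mathbb G$. By Step 1, $SuS^{-1}|_U$ is therefore multiplication by some $y'\in A$. Since $S\phi_0=1$,
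$$y'=SuS^{-1}(1)=S(y\phi_0).$$
But $y\phi_0$ is a scalar multiple of $\phi_0$. So $y'$ is a scalar, and hence so is $u|_U$.

**Step 3: the factorization.**

By Step 2, the map $\mathbb G\to PGL(U)$ factors through $SL_2(\mathbb C)$. This group is simply connected, so we obtain an algebraic representation $\alpha:SL_2(\mathbb C)\to GL(U)$ with
$$\rho(g)|_U\in\mathbb C^\times\alpha(g)\qquad(g\in\Gamma(M)).$$

Fix $\gamma\in SL_2(\mathbb Z)$. The representations $g\mapsto\rho(\gamma)\alpha(g)\rho(\gamma)^{-1}$ and $g\mapsto\alpha(\gamma g\gamma^{-1})$ agree projectively on $\Gamma(M)$, and hence on $SL_2(\mathbb C)$. They agree exactly, because $SL_2(\mathbb C)$ has no nontrivial characters.

Therefore $\eta(\gamma)=\alpha(\gamma)^{-1}\rho(\gamma)|_U$ commutes with $\alpha$. It follows that $\eta$ is a representation, and it is scalar on $\Gamma(M)$.

Now $\eta(\mathfrak t)$ is semisimple and $\alpha(\mathfrak t)$ is unipotent. Uniqueness of the Jordan decomposition gives $\alpha(\mathfrak t)=e^n$ and $\eta(\mathfrak t)\in\mathbb C^\times\theta_s$. Since $1\in U$ and $\theta_{\mathbf 1}=1$, the projective order of $\eta(\mathfrak t)$ is $N$.

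**Step 4: the level is $N$.**

It suffices to know that $\Gamma(N)$ is generated by $\Gamma(M)$ and the conjugates of $\mathfrak t^N$. This is Wohlfahrt's lemma [W], and we recall the proof.

By the Chinese remainder theorem, we may work in $SL_2(\mathbb Z/p^e)$. If $p\nmid N$, the conjugates of $\mathfrak t^N$ generate this group.

If $p\mid N$, each matrix congruent to $1$ modulo $N$ is a product of a lower unipotent, a diagonal and an upper unipotent matrix, all congruent to $1$. The unipotent factors are conjugates of powers of $\mathfrak t^N$. Every possible diagonal factor occurs in the factorization of some
$$\begin{pmatrix}1-x&x\\-x&1+x\end{pmatrix},\qquad N\mid x,$$
and this matrix is conjugate to $\mathfrak t^x$. This completes the proof of B(2).

**Step 5: proof of B(3).**

By Proposition 7 and density, $\alpha(g)A=e^{(g\cdot0)n}A$ for all $g\in SL_2(\mathbb C)$ with $g\cdot0\ne\infty$. So $A$ is stable under $\alpha$ of the lower triangular subgroup. Comparing with $\rho(g)A$ for the generators $g=\mathfrak t,\mathfrak u$ shows that $A$ is also $\eta$-stable.

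Hence $G=\rho(\mathfrak s)A=\alpha(\mathfrak s)A$ is stable under $\eta$ and under $\alpha$ of the upper triangular subgroup. Let $W_k$ be its weight spaces for the diagonal torus. These are $\eta$-stable, and they consist of highest weight vectors because $nG=0$.

The spaces $\alpha(g)G=\rho(g)G$, for $g\in SL_2(\mathbb Z)$, span $U$. Therefore $U\cong\bigoplus_k\mathrm{Sym}^k(\mathbb C^2)\otimes W_k$.

**Step 6: proof of Theorem A.**

The subspace $\mathrm{Hig}\subseteq G$ is $\rho$-stable, so it is $\alpha$-stable by density of $\Gamma(M)$. The element $\alpha(\mathfrak t)=e^n$ acts trivially on it. The conjugates of $\mathfrak t$ generate $SL_2(\mathbb C)$, so $\alpha$ is trivial on $\mathrm{Hig}$.

Thus $\rho=\eta$ on $\mathrm{Hig}$, and $\Gamma(N)$ acts there by scalars. The nonzero vectors $\phi_{P_i}$ have $T$-eigenvalues $\theta_{X_i}$, including $\theta_{\mathbf 1}=1$. So both the order and the projective order of $T|_{\mathrm{Hig}}$ equal $N$, and the level is exactly $N$. ∎

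## 7. Proof of Theorem C

The semisimple proofs in [KSZ, NS1] use the trace of a rotation of prime order. Without semisimplicity such traces can grow polynomially. We therefore use rotations of order $p^j$ and pass to a $p$-adic limit.

**Lemma 8.** Let $D\ne0$ be an algebraic integer, $N$ a positive integer, and $f$ a complex polynomial. For each maximal ideal $\mathfrak p\not\ni N$ of the ring of algebraic integers, of residue characteristic $p$, suppose that $f(p^j)$ is an algebraic integer with
$$f(p^j)\equiv D^{\,p^j-1}\pmod{\mathfrak p}$$
for all sufficiently divisible $j$. Then no such $\mathfrak p$ contains $D$.

*Proof.* By interpolation, the coefficients of $f$ lie in a number field. Hence $f(p^j)\to f(0)$ $\mathfrak p$-adically. It follows that $f(0)\equiv1\pmod{\mathfrak p}$ if $D\notin\mathfrak p$, and $f(0)\equiv0\pmod{\mathfrak p}$ if $D\in\mathfrak p$.

The first case occurs for infinitely many $p$, so $f(0)=1$. The second case is then impossible. ∎

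**Proof of C(1).** Let $d_i=\mathrm{FPdim}(X_i)$ and $D=\mathrm{FPdim}(\mathcal C)$. For positive $m\equiv1\pmod N$, put
$$f(m)=\sum_id_i\,B^{P_i}_{(1,m)}(\phi_0,\phi_0).$$
We have $(1,m)=\mathfrak u^m(1,0)$, and $\tilde T^N$ is unipotent. So (5) shows that $f$ is a polynomial in $m$.

By Lemma 3, $B^P_{(1,m)}(\phi_0,\phi_0)=\sum_\zeta m_{00}(\zeta)\zeta$. By (7), only $m$-th roots of unity occur in this sum. Evaluating $F_{P^{\otimes m}}$ at $\mathbf 1$ shows that
$$\sum_\zeta m_{00}(\zeta)=\dim\mathrm{Hom}(P^{\otimes m},\mathbf 1).$$

Let $\delta$ be the linear functional $[Q]\mapsto\dim\mathrm{Hom}(Q,\mathbf 1)$ on the commutative ring of classes of projective objects. The regular element $\mathsf R=\sum_id_i[P_i]$ satisfies $\delta(\mathsf R)=1$ and $\mathsf R^2=D\mathsf R$ [EGNO, §6.1].

Take $\mathfrak p\not\ni N$ and $m=p^j$ with $j$ sufficiently divisible. Then $m\equiv1\pmod N$ and $d_i^m\equiv d_i\pmod{\mathfrak p}$. Also, every $m$-th root of unity is congruent to $1$ modulo $\mathfrak p$. Hence
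$$f(m)\equiv\sum_id_i^m\,\delta([P_i]^m)\equiv\delta(\mathsf R^m)=D^{m-1}\pmod{\mathfrak p}.$$
Lemma 8 applies. ∎

**Proof of C(2).** In this proof $S$ denotes the antipode of $H$ and $N=\mathrm{qexp}(H)$. By definition, $N$ is the least positive integer for which the $N$-th power of the Drinfeld element of the double of $H$ is unipotent. Put
$$\Psi_k(h)=h_{(1)}S^{-2}(h_{(2)})\cdots S^{-2k+2}(h_{(k)}).$$
By [EG, Proposition 2.5(5) and Corollary 2.4], $S^{2N}=\mathrm{id}$ and $\Psi_N$ is unipotent under convolution. The map $\Psi_{Nj}$ is the $j$-th convolution power of $\Psi_N$, so it is polynomial in $j$. Thus
$$f(m)=\mathrm{Tr}(\Psi_{m-1}\circ S^{-1})$$
is a polynomial in $m$ for $m\equiv1\pmod N$, $m>1$.

We realize $f(m)$ as the trace of a rotation, adapting the indicators of [KMN, Sh]. Let $V_m$ be the space of coinvariants of $H^{\otimes m}$ under the diagonal left action.

Coinvariants of a tensor product satisfy $[hx\otimes y]=[x\otimes S(h)y]$. The map $[a\otimes y]\mapsto S(a)y$ identifies $V_m$ with $H^{\otimes(m-1)}$. Define
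$$E[a\otimes y]=[y\otimes S^2(a)]\qquad(a\in H,\ y\in H^{\otimes(m-1)}).$$
This is well defined because $S(h_{(2)})S^2(h_{(1)})=\epsilon(h)1$. Clearly $E^m=(S^2)^{\otimes m}$. Since $N\mid m-1$, the operator $E'=E^{1-m}$ satisfies $(E')^m=1$.

Put $k=m-1$ and $b=S^{-1}(a_1)$. Under the identification above,
$$E'(a_1\otimes\cdots\otimes a_k)=b_{(1)}S^{-2}(a_2)\otimes\cdots\otimes b_{(k-1)}S^{-2}(a_k)\otimes b_{(k)} .$$
Contracting the tensor factors from last to first gives $\mathrm{Tr}\,E'=\mathrm{Tr}(\Psi_k\circ S^{-1})=f(m)$.

For $m=p^j\equiv1\pmod N$, every eigenvalue of $E'$ is a root of unity congruent to $1$ modulo any $\mathfrak p$ above $p$. Hence
$$f(m)\equiv\dim V_m=(\dim H)^{m-1}\pmod{\mathfrak p}.$$
Lemma 8 with $D=\dim H$ completes the proof. ∎
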